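\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{defn*}{Definition}
\newtheorem*{rem*}{Remark}
\newtheorem*{mainques*}{Main questions}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Counting rational points on missing digits sets in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^d$ be a missing digits set of Hausdorff dimension $s\geq1$, and let $k$ be the largest dimension of a flat disc contained in $K$. We prove that $K$ contains $T^{\max\{s,k+1\}+o(1)}$ rational points with denominator at most $T$. This solves the counting problem of Broderick, Fishman and Reich for all such sets, including the Sierpi\'nski carpet and the Menger sponge. For the Sierpi\'nski gasket we obtain the asymptotic formula $18\pi^{-2}T^2+O(T^{\log3/\log2+\eps})$, in which the exponent $\log3/\log2$ is optimal. The proofs combine a fractal uncertainty principle with the distribution of sums of few powers of the base modulo a typical integer.
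\end{abstract}
\maketitle

\section{Introduction}

\subsection{Rational points on fractals: a conjecture of Broderick, Fishman and Reich}
Mahler \cite{Ma} asked how well points of the Cantor set can be approximated by rationals that themselves lie in the set. To answer this, one needs to know how many such rationals there are. We study this counting problem in every ambient dimension.

\begin{defn*}
Fix $b\geq2$ and $D\subset\{0,\dots,b-1\}^d$ with $\#D\geq2$. The associated missing digits set is
\[
K=\Big\{\sum_{j\geq1}b^{-j}a_j:\ a_j\in D\Big\}.
\]
Its Hausdorff and box dimensions equal $s=\log\#D/\log b$. Its flat dimension $k$ is the largest dimension of an affine subspace in which $K$ has non-empty relative interior. Thus $k=0$ exactly when $K$ contains no line segment.
\end{defn*}

\begin{defn*}
The height $H(x)$ of $x\in\mathbb Q^d$ is the least integer $q\geq1$ with $qx\in\Z^d$. We put
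\[
N_K(q)=\#(K\cap q^{-1}\Z^d),\qquad R_K(T)=\#\{x\in K\cap\mathbb Q^d: H(x)\leq T\}.
\]
\end{defn*}

The images of a single rational point under the similarities of $K$ already give $R_K(T)\gg T^s$. On the line, this is expected to be nearly the truth.

\begin{conj*}[Broderick, Fishman and Reich \cite{BFR}]
The middle third Cantor set satisfies $R_K(T)\ll_\eps T^{s+\eps}$ for every $\eps>0$.
\end{conj*}

See \cite{FS} for related conjectures and \cite{RSTW} for heuristics and numerical evidence. The same bound cannot hold for all missing digits sets in the plane, because one side of the Sierpi\'nski carpet carries $\gg T^2$ rational points. This leads to the following questions.

\begin{mainques*}
(1) What is the growth exponent of $R_K(T)$ for a missing digits set in $\R^d$? Are flat pieces the only reason for it to exceed $s$?

(2) How often is $N_K(q)$ unusually large?
\end{mainques*}

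\begin{thm*}[Known results] Let $K$ be a missing digits set.
\begin{itemize}
\item[(1)] The spacing of rational points gives $R_K(T)\ll T^{\min\{2s,s+1\}}$. See Schleischitz \cite{Sch} for bounds of this kind.
\item[(2)] Chow, Varj\'u and Yu \cite{CVY}: if $d=1$, $b\geq5$ and one digit is missing, then $R_K(T)\ll T^{2s-\rho}$ for some $\rho>0$.
\end{itemize}
\end{thm*}

\begin{rem*}
Chow and Yu \cite{CY} proved counting estimates in higher dimensions for missing digits sets of large Fourier $l^1$-dimension. We know of no earlier determination of the exponent for the Sierpi\'nski gasket, the Sierpi\'nski carpet or the Menger sponge.
\end{rem*}

\subsection{Statements of the main results}
Our first theorem needs no assumption on the size of the base or on the Fourier transform of the natural measure.

\begin{thmx}\label{A}
Every missing digits set satisfies
\[
\sum_{q\leq T}N_K(q)=T^{\max\{s,k+1\}+o(1)}.
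\]
If $s\geq1$, then also $R_K(T)=T^{\max\{s,k+1\}+o(1)}$.
\end{thmx}

\begin{rem*}
The gasket, the carpet and the Menger sponge all have $k=1$ (see Section \ref{flat}). Their exponents are therefore $2$, $2$ and $\log20/\log3=2.72\ldots$. The spacing bounds are $2.58\ldots$, $2.89\ldots$ and $3.72\ldots$.
\end{rem*}

The next theorem answers the second question.

\begin{thmx}\label{B}
Let $K$ be a missing digits set with $s>k$, and let $0<\theta<1$. Then
\[
\#\{q\leq T: N_K(q)\geq T^{k+\theta(s-k)}\}=T^{1-\theta+o(1)}.
\]
\end{thmx}

For the Sierpi\'nski gasket $\G$, given by $b=2$ and $D=\{(0,0),(1,0),(0,1)\}$, we can separate the flat pieces from the rest. An \emph{edge} of $\G$ is a side of the outer triangle or of one of the removed triangles.

\begin{thmx}\label{C}
Let $s=\log3/\log2$. For every $\eps>0$,
\[
R_\G(T)=\frac{18}{\pi^2}T^2+O_\eps(T^{s+\eps}),
\]
and the error is not $o(T^s)$. The number of points counted by $R_\G(T)$ that lie on no edge is $T^{s+o(1)}$.
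\end{thmx}

Finally, we return to Mahler's question.

\begin{thmx}\label{D}
Let $K$ be a missing digits set with $s\geq k+1$, such as the Menger sponge, and let $v\geq1$. The set of $x\in K$ for which $|x-r|\leq H(r)^{-v}$ has infinitely many solutions $r\in K\cap\mathbb Q^d$ has Hausdorff dimension $s/v$.
\end{thmx}

\subsection{A weight on the denominators}
The upper bounds in Theorems \ref{A} and \ref{B} use only invariance under multiplication by $b$. Write $\T^d=\R^d/\Z^d$. We call a non-empty closed set $K\subset\T^d$ \emph{invariant} if $bK\subset K$. For such a set, $s$ denotes the upper box dimension, $k$ denotes the largest dimension of a translate of a subtorus contained in $K$, and $N_K(q)=\#\{x\in K:qx=0\}$. Lemma \ref{flats} shows that the two meanings of $k$ agree.

\begin{thm}\label{weight}
Let $K\subset\T^d$ be invariant and let $\eps>0$. For all large $T$ there are numbers $W(q)\in[1,T]$, $q\leq T$, such that
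\[
\sum_{q\leq T}W(q)\leq T^{1+\eps}\qquad\text{and}\qquad N_K(q)\leq T^{k+\eps}W(q)^{s-k}.
\]
\end{thm}

One may think of $W(q)$ as a substitute for the largest divisor of $q$ of the form $b^j$ or $b^j-1$. It measures how unevenly sums of few powers of $b$ are distributed modulo $q$.

The proof runs as follows. Any probability measure on $K$ has large Fourier coefficients along geometric progressions of ratio $b$. H\"older's inequality then produces fairly large coefficients at many sums of a small multiple of $\log T$ terms of such a progression. For most $q$, these sums are well spread modulo $q$. On the other hand, a measure on $q^{-1}\Z/\Z$ that branches at many scales has few large coefficients. So for most $q$, the rational points of $K$ with denominator $q$ branch in at most $k$ directions at most scales.

Several ingredients come from earlier work. The first step is a variant of Rajchman's argument for $H$-sets, see \cite[Chapter IX]{Zy}. The H\"older step is standard in the study of exponential sums, see \cite{BGK}. The divisor bound was used to average over denominators on fractals by Yu \cite{Yu} and in \cite{CVY}. Lemma \ref{prune} is a form of Bourgain's regularization of trees \cite{Bo}. Lemma \ref{fup} is a version of the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}, with branching required only at some scales. The bound that we deduce from it is related to Khalil's flattening theorem \cite{Kh}.

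\subsection{Further comments}
When $s<1$, Theorem \ref{A} determines the exponent of $\sum_{q\leq T} N_K(q)$, but for distinct points it gives only $R_K(T)\ll T^{1+\eps}$. This improves the spacing bound when $s>1/2$. It does not prove the conjecture above for the middle third Cantor set. We also do not obtain an asymptotic formula for the carpet, whose horizontal lines are indexed by that Cantor set.

\section{Structure of this paper}
Section \ref{prelim} collects some elementary facts. Section \ref{trees} proves the uncertainty principle, and Section \ref{sums} uses it to construct the weight $W$. Theorems \ref{weight}, \ref{A} and \ref{B} are proved in Section \ref{count}. Theorem \ref{C} is proved in Section \ref{gasket}, which does not depend on Section \ref{count}. Section \ref{dio} deduces Theorem \ref{D}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $e(t)=e^{2\pi it}$ and $\hat\nu(h)=\int e(h\cdot x)\,d\nu(x)$. We identify $\T^d$ with $[0,1)^d$ when convenient. Both $\#S$ and $|S|$ denote cardinality. Constants in $\ll$ and $\gg$ may depend on everything fixed before $T$, while the constant in an exponent $O(\eps)$ depends only on $d$.

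\subsection{Lacunary sums}
The following inequality is classical \cite[Chapter V]{Zy}.

\begin{lma}\label{lac}
If $J$ is a set of $L$ non-negative integers and $p\geq 2$ is even, then
\[
\int_0^1\Big|\frac1L\sum_{j\in J}e(b^jx)\Big|^pdx\leq\Big(\frac{16ep}{L}\Big)^{p/2}.
\]
\end{lma}
\begin{proof}
Split $\sum_{j\in J} e(b^jx)$ according to the parity of $j$, and then into real and imaginary parts. Let $U$ be one of the four resulting sums. Its frequencies satisfy no non-trivial relation with coefficients $0,\pm1$. Since $e^{\lambda t}\leq\cosh\lambda+t\sinh\lambda$ for $|t|\leq1$, we get $\int e^{\lambda U}\leq(\cosh\lambda)^L\leq e^{\lambda^2L/2}$ for all real $\lambda$. Hence $\int U^p\leq p!\,\lambda^{-p}e^{\lambda^2L/2}$. Taking $\lambda^2=p/L$ gives $\|U\|_p\leq\sqrt{epL}$. Now apply the triangle inequality.
\end{proof}

\subsection{Divisors}
A non-zero integer of size $T^{O(1)}$ has $T^{o(1)}$ divisors. In Section \ref{gasket} we need a bound for much larger integers.

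\begin{lma}\label{rankin}
If $u$ is a non-zero integer with $\log|u|\ll(\log T)^2$, then $u$ has at most $T^{1/2+o(1)}$ divisors in $[1,T]$.
\end{lma}
\begin{proof}
The integer $u$ has $\omega\ll(\log T)^2$ distinct prime factors. For any fixed $\sigma\in(1/2,1)$, the number of divisors in question is at most
\[
T^\sigma\prod_{p\mid u}(1-p^{-\sigma})^{-1}\leq T^\sigma\exp(O(\omega^{1-\sigma}))=T^{\sigma+o(1)}.\qedhere
\]
\end{proof}

\subsection{Flat pieces of missing digits sets}\label{flat}
Let $K$ be a missing digits set. Its image $\overline K$ in $\T^d$ is invariant and has the same box dimension, and $N_{\overline K}(q)\leq N_K(q)\leq2^dN_{\overline K}(q)$. Put $D_j=D+bD+\dots+b^{j-1}D$. Then $\#D_j=b^{sj}$ and $b^jK=D_j+K$.

\begin{lma}\label{flats}
The flat dimension $k$ of $K$ is the largest dimension of a translate of a subtorus contained in $\overline K$. Moreover, $\overline K$ contains a translate of a $k$-dimensional subtorus by a rational point.
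\end{lma}
\begin{proof}
Let $V$ be a linear subspace, and suppose that $K$ contains a neighbourhood of $x$ in $x+V$. Let $y$ be a limit point of $b^jx$ in $\T^d$. For $v\in V$ and large $j$ we have $b^j(x+b^{-j}v)\in\overline K$, so $y+v\in\overline K$. The closure of the image of $V$ is a subtorus of dimension at least $\dim V$. Conversely, if $x+V\subset K+\Z^d$, then by Baire's theorem an integer translate of $K$ has interior in $x+V$. This proves the first claim.

For the second claim we may assume $k<d$. Put $\tilde K=K+\Z^d$. After a change of basis of $\Z^d$, the closed set
\[
Y=\{y\in\R^{d-k}:\{y\}\times\R^k\subset\tilde K\}
\]
is non-empty. Each $b^j\tilde K$ is a union of integer translates of the compact set $K$. Hence the sets $(b^j\tilde K-w)\cap[0,1]^d$, for $j\geq0$ and $w\in\Z^d$, form a finite family. For $z\in\Z^{d-k}$ we have
\[
(b^jY-z)\cap[0,1]^{d-k}=\bigcap_{w\in\Z^k}\big\{t\in[0,1]^{d-k}:\{t\}\times[0,1]^k\subset b^j\tilde K-(z,w)\big\},
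\]
so these sets also form a finite family.

Fix $y\in Y$ and put $z_j=\lfloor b^jy\rfloor$ and $Y_j=(b^jY-z_j)\cap[0,1]^{d-k}$. Choose $i<j$ with $Y_i=Y_j$. The contraction $t\mapsto b^{i-j}(t+z_j)-z_i$ maps the non-empty compact set $Y_j$ into $Y_i=Y_j$. Its fixed point is rational and lies in $Y_i$. Thus $Y$ contains a rational point.
\end{proof}

The gasket and the carpet contain segments and have empty interior, so they have $k=1$. The Menger sponge also contains segments. It misses every point with two coordinates in $(1/3,2/3)$, whereas any two-dimensional subtorus of $\T^3$ maps onto one of the coordinate two-tori. So the sponge has $k=1$ as well.

\section{Trees and an uncertainty principle}\label{trees}

\subsection{Homogeneous sets}
Fix integers $B\geq2$ and $m\geq1$. A \emph{cube of level $i$} is a set $u+[0,B^{-i})^d\subset[0,1)^d$ with \emph{corner} $u\in B^{-i}\Z^d$. Let $X\subset[0,1)^d$ be non-empty, with at most one point in each cube of level $m$. The cubes of level at most $m$ that meet $X$ are its \emph{nodes}. They form a tree under inclusion. The \emph{natural measure} on $X$ is the law of the point reached from the root by repeatedly choosing a child uniformly at random.

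Let $h\in\Z^d\setminus\{0\}$. We say that $h$ \emph{splits} a node of level $i<m$ if the node has two children whose corners satisfy $|h\cdot(u-u')|\geq2\|h\|_1B^{-i-1}$. Arbitrary points $x,x'$ of these two cubes then satisfy
\begin{equation}\label{split}
\|h\|_1B^{-i-1}\leq|h\cdot(x-x')|\leq\|h\|_1B^{-i}.
\end{equation}
If $h$ does not split the node, then the integer $B^{i+1}h\cdot u$ takes at most $2\|h\|_1$ values on the corners of its children. Any $l$ independent linear forms can be completed to a basis by $d-l$ coordinates. Therefore, if $l$ linearly independent vectors with $\|h\|_1\leq A$ all fail to split a node, then
\begin{equation}\label{children}
\text{the node has at most }(2A)^lB^{d-l}\text{ children.}
\end{equation}

Let $\cH\subset\Z^d\setminus\{0\}$ be finite. We call $X$ \emph{$\cH$-homogeneous} if, at each level, each $h\in\cH$ splits either all nodes or none. We then write $S(h)\subset\{0,\dots,m-1\}$ for the set of levels at which $h$ splits the nodes.

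\begin{lma}\label{prune}
Every $X$ as above has an $\cH$-homogeneous subset of size at least $2^{-m\#\cH}\#X$.
\end{lma}
\begin{proof}
Treat the levels $i=m-1,\dots,0$ in turn. Classify the current nodes of level $i$ by the set of $h\in\cH$ that split them. Keep only the points in the class that contains the most points. This deletes whole nodes of level $i$, so it does not change the children of any surviving node of level $i$ or greater.
\end{proof}

\subsection{Branching in space and in frequency}
A set of frequencies $\Xi\subset\{0,\dots,B^m-1\}$ gives the subset $B^{-m}\Xi$ of $[0,1)$, to which these definitions apply with $d=1$.

\begin{lma}\label{fup}
Let $h\in\Z^d\setminus\{0\}$ and $B\geq2\|h\|_1$. Let $X$ be $\{h\}$-homogeneous, with natural measure $\nu$. Let $B^{-m}\Xi$ be $\{1\}$-homogeneous, with set of splitting levels $S'$. Put $I=\{i\in S(h):m+1-i\in S'\}$. Then
\[
\min_{\xi\in\Xi}|\hat\nu(\xi h)|\leq e^{-\eta|I|},\qquad\text{where }\eta=\frac{B^{-2d-6}}{2d+8}.
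\]
\end{lma}
\begin{proof}
We may assume that $I$ is non-empty. Put $P=2d+8$ and $\eta_0=B^{-2d-6}$. Choose $i_1<\dots<i_t$ in $I$ with consecutive differences at least $P$ and with $t\geq|I|/P$. Set $i_{t+1}=i_t+P$.

\subsubsection*{Step 1: A binary family of frequencies}
For $\omega\in\{0,1\}^t$, descend the tree of $B^{-m}\Xi$ as follows. At level $m+1-i_r$, let $\omega_r$ select one of two fixed children that witness the splitting. At all other levels take the leftmost child. This gives $\xi(\omega)\in\Xi$. Put
\[
\Delta_r(\omega)=\xi(0,\dots,0,\omega_r,\dots,\omega_t)-\xi(0,\dots,0,\omega_{r+1},\dots,\omega_t).
\]
Then $\xi(\omega)=\xi(0)+\sum_r\Delta_r$. We have $\Delta_r=0$ if $\omega_r=0$, while \eqref{split} gives
\begin{equation}\label{delta}
B^{i_r-2}\leq|\Delta_r|\leq B^{i_r-1}\quad\text{if }\omega_r=1.
\end{equation}

\subsubsection*{Step 2: Separating the scales}
Let $x$ have law $\nu$, and let $\omega$ be uniform and independent of $x$. Put $y=h\cdot x$ and $y_r=h\cdot u_r$, where $u_r$ is the corner of the cube of level $i_{r+1}$ containing $x$. For a suitable function $\phi$ of modulus one,
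\[
\E|\hat\nu(\xi(\omega)h)|=\E\Big[\phi(\omega)\,e(y\xi(0))\prod_{r}e(y_r\Delta_r)\prod_re((y-y_r)\Delta_r)\Big].
\]
Here $y-y_r$ depends only on $x$, and $\Delta_r$ depends only on $\omega$. Also
\[
\sup|y-y_r|\cdot\sup|\Delta_r|\leq\|h\|_1B^{-i_{r+1}+i_r-1}\leq\tfrac12B^{-P}.
\]
Expand each factor of the last product in its Taylor series. This writes the product as a linear combination of functions $f(x)g(\omega)$ with $|f|,|g|\leq1$. The absolute values of the coefficients sum to at most $\exp(\pi B^{-P}t)\leq e^{\eta_0t}$. It is therefore enough to prove that
\begin{equation}\label{bilinear}
\Big|\E\Big[f(x)g(\omega)\prod_re(y_r\Delta_r)\Big]\Big|\leq e^{-2\eta_0t}\quad\text{whenever }|f|,|g|\leq1.
\end{equation}

\subsubsection*{Step 3: A gain at each scale}
Define $g_0=g$ and $g_r=\E_{\omega_r}[e(y_r\Delta_r)g_{r-1}]$. The function $g_r$ depends only on $\omega_{r+1},\dots,\omega_t$ and on the cube of level $i_{r+1}$ containing $x$. The left side of \eqref{bilinear} equals $|\E fg_t|$, which is at most $(\E|g_t|^2)^{1/2}$.

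Fix $\omega_{r+1},\dots,\omega_t$ and a node $Q$ of $X$ of level $i_r$. On $Q$, the function $g_{r-1}$ takes a value $\gamma_0$ when $\omega_r=0$ and a value $\gamma_1$ when $\omega_r=1$. Let $\Delta$ be the value of $\Delta_r$ in the second case, and put $z=\E[e(y_r\Delta)\mid x\in Q]$. Then
\[
\E\big[|g_r|^2\mid x\in Q\big]=\frac{|\gamma_0|^2+|\gamma_1|^2+2\operatorname{Re}(\overline{\gamma_0}\gamma_1z)}4\leq\frac{1+|z|}2\cdot\frac{|\gamma_0|^2+|\gamma_1|^2}2.
\]
Take two independent samples $x,x'$ conditioned on $Q$. With probability at least $2B^{-2d}$, one lies in each of the two children that witness the splitting of $Q$ by $h$. In that event, \eqref{split} and \eqref{delta} give $B^{-3}\leq|(y_r-y_r')\Delta|\leq1/2$. Since $1-\cos2\pi u\geq8u^2$ for $|u|\leq1/2$, we obtain
\[
1-|z|^2=\E\big[1-\cos\big(2\pi(y_r-y_r')\Delta\big)\big]\geq16\eta_0.
\]
Hence $(1+|z|)/2\leq1-4\eta_0$. Averaging over $Q$ and $\omega_{r+1},\dots,\omega_t$ gives $\E|g_r|^2\leq(1-4\eta_0)\E|g_{r-1}|^2$, and \eqref{bilinear} follows.
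\end{proof}

\section{Sums of few powers of the base}\label{sums}
We now construct the weight. It controls all homogeneous sets with a given denominator at once.

\begin{prop}\label{core}
Let $\cH\subset\Z^d\setminus\{0\}$ be finite and let $c,\eps\in(0,1)$. Let $B$ be an integer with $B\geq2\max_{h\in\cH}\|h\|_1$ and $B^\eps\geq4$. Fix any sufficiently large integer $M$, and put $m=\lceil\log_BT\rceil$ and $L=Mm$. For all large $T$ there are numbers $W(q)\in[1,T]$, with $\sum_{q\leq T}W(q)\leq T^{1+\eps}$, that have the following property.

Let $q\leq T$, and let $X\subset[0,1)^d\cap q^{-1}\Z^d$ be $\cH$-homogeneous, with natural measure $\nu$. If $h_1,\dots,h_l\in\cH$, where $1\leq l\leq d$, satisfy
\begin{equation}\label{bias}
\frac1L\sum_{j=0}^{L-1}\prod_{a=1}^l|\hat\nu(b^jh_a)|\geq c,
\end{equation}
then
\[
B^{|S(h_1)\cup\dots\cup S(h_l)|}\leq T^{(d+3)\eps}W(q).
\]
\end{prop}
\begin{proof}
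Since $q\leq B^m$, each cube of level $m$ contains at most one point of $X$, so Section \ref{trees} applies. Let $\eta$ be as in Lemma \ref{fup} and put $\delta=\eps\eta$.

\subsubsection*{Step 1: The weight}
Choose $\rho\in(0,1)$ with $2\rho\log(1/c)<\delta$, and put $r=\lceil\rho m\rceil$. For large $T$ we have $c^{2r}\geq2e^{-\delta m}$. Let
\[
Z=b^{j_1}+\dots+b^{j_r}-b^{j_{r+1}}-\dots-b^{j_{2r}},
\]
where the exponents are independent and uniform on $\{0,\dots,L-1\}$. Let $Z'$ be an independent copy of $Z$, and define
\[
W(q)=\max\{1,\ T\,\PP(Z\equiv Z'\bmod q)\}.
\]
Suppose that $M\geq64eB^{1/(2\rho)}$. Lemma \ref{lac} with $p=4r$ gives
\[
\PP(Z=Z')\leq(64e/M)^{2r}\leq B^{-m}\leq1/T.
\]
Moreover $|Z-Z'|\leq2rb^L=T^{O(1)}$. By the divisor bound,
\[
\sum_{q\leq T}\PP(Z\equiv Z'\bmod q)\leq T\,\PP(Z=Z')+T^{o(1)}=T^{o(1)}.
\]
So $\sum_{q\leq T} W(q)\leq T^{1+\eps}$ for large $T$.

\subsubsection*{Step 2: Many large coefficients}
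Let $\sigma$ be the law of $\sum_ah_a\cdot x_a$ modulo one, where $x_1,\dots,x_l$ are independent with law $\nu$. The function $\hat\sigma(\xi)=\prod_a\hat\nu(\xi h_a)$ has period $q$. Put
\[
E=\{0\leq\xi<q:|\hat\sigma(\xi)|\geq e^{-\delta m}\}.
\]
Choose $\zeta_j$ of modulus one with $\zeta_j\hat\sigma(b^j)=|\hat\sigma(b^j)|$. By \eqref{bias}, H\"older's inequality and expansion of the power,
\[
c^{2r}\leq\int\Big|\frac1L\sum_{j=0}^{L-1}\zeta_je(b^jt)\Big|^{2r}d\sigma(t)\leq\E|\hat\sigma(Z)|.
\]
It follows that $\PP(Z\bmod q\in E)\geq e^{-\delta m}$. By Cauchy--Schwarz,
\begin{equation}\label{many}
\PP(Z\equiv Z'\bmod q)\geq\frac{e^{-2\delta m}}{|E|}\geq\frac{B^{-\eps m}}{|E|}.
\end{equation}

\subsubsection*{Step 3: Few large coefficients}
By Lemma \ref{prune}, there is $\Xi\subset E$ with $|\Xi|\geq2^{-m}|E|$ such that $B^{-m}\Xi$ is $\{1\}$-homogeneous. Let $S'$ be its set of splitting levels. By \eqref{children}, $|\Xi|\leq2^mB^{|S'|}$.

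For every $\xi\in\Xi$ and every $a$ we have $|\hat\nu(\xi h_a)|\geq e^{-\eps\eta m}$. Lemma \ref{fup} therefore shows that at most $\eps m$ levels $i\in S(h_a)$ have $m+1-i\in S'$. Write $S=\bigcup_aS(h_a)$. The map $i\mapsto m+1-i$ sends $S\setminus\{0,1\}$ injectively into $\{0,\dots,m-1\}$, so
\[
|S'|\leq m-|S|+2+d\eps m.
\]
As $4^m\leq B^{\eps m}$, we get $|E|\leq B^{m-|S|+2+(d+1)\eps m}$. Combining this with \eqref{many} and $B^m\leq BT$, we find that for large $T$
\[
B^{|S|}\leq B^{m+2+(d+2)\eps m}\,\PP(Z\equiv Z'\bmod q)\leq T^{(d+3)\eps}W(q).\qedhere
\]
\end{proof}

\section{Counting rational points on invariant sets}\label{count}

\subsection{Fourier coefficients that cannot be small}

\begin{lma}\label{compact}
Let $K\subset\T^d$ be invariant with $k<d$. There are a finite set $\cH\subset\Z^d\setminus\{0\}$ and $c_0\in(0,1)$ such that every probability measure $\nu$ on $K$ satisfies $|\hat\nu(h)|\geq c_0$ for $d-k$ linearly independent vectors $h\in\cH$.
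\end{lma}
\begin{proof}
Given $\nu$, let $\Gamma$ be the group generated by $\{h:\hat\nu(h)\neq0\}$. Translation by an element of the annihilator of $\Gamma$ changes no Fourier coefficient of $\nu$, so it preserves $\nu$. Thus the support of $\nu$ contains a translate of a subtorus of dimension $d-\operatorname{rank}\Gamma$. It follows that $\operatorname{rank}\Gamma\geq d-k$.

Consider the sets $\{\nu:|\hat\nu(h_a)|>c\text{ for all }a\}$, indexed by $c\in(0,1)$ and by linearly independent tuples $(h_1,\dots,h_{d-k})$. They form an open cover of the weak-$*$ compact space of probability measures on $K$. Take a finite subcover.
\end{proof}

\subsection{Proof of Theorem \ref{weight}}
If $k=d$, take $W=1$. Otherwise let $\cH$ and $c_0$ be as in Lemma \ref{compact}, and put $A=\max_{h\in\cH}\|h\|_1$. We may assume $\eps<1$. Choose a power $B$ of $b$ so large that $B^\eps\geq2^{\#\cH}(2A)^d$ and that $K$ meets at most $B^{s+\eps}$ cubes of level one. Apply Proposition \ref{core} with $c=(c_0/\#\cH)^d$.

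Fix $q\leq T$ with $N_K(q)>0$. By Lemma \ref{prune}, the set $\{x\in K:qx=0\}$ has an $\cH$-homogeneous subset $X$ with $N_K(q)\leq2^{m\#\cH}\#X$. Let $\nu$ be its natural measure.

For each $j$, the image of $\nu$ under multiplication by $b^j$ is a probability measure on $K$. By Lemma \ref{compact} and the pigeonhole principle, there is a linearly independent tuple $h_1,\dots,h_{d-k}\in\cH$ such that $\min_a|\hat\nu(b^jh_a)|\geq c_0$ for at least $L/(\#\cH)^d$ values of $j<L$. Thus \eqref{bias} holds, and $S=\bigcup_aS(h_a)$ satisfies
\[
B^{|S|}\leq T^{(d+3)\eps}W(q).
\]

Multiplication by $B^i$ maps the children of a node of level $i$ to distinct cubes of level one that meet $K$. So every node has at most $B^{s+\eps}$ children. By \eqref{children}, a node whose level is outside $S$ has at most $(2A)^dB^k$ children. Therefore
\[
N_K(q)\leq2^{m\#\cH}(2A)^{dm}B^{k(m-|S|)+(s+\eps)|S|}\leq T^{k+O(\eps)}W(q)^{s-k}.
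\]
Since $\eps$ is arbitrary, the theorem follows.\qed

\subsection{Proofs of Theorems \ref{A} and \ref{B}}
We apply Theorem \ref{weight} to $\overline K$. Since $1\leq W(q)\leq T$, we have $W(q)^{s-k}\leq\max\{1,T^{s-k-1}\}W(q)$. Hence
\[
R_K(T)\leq\sum_{q\leq T}N_K(q)\ll T^{\max\{s,k+1\}+2\eps}.
\]
If $s>k$ and $N_K(q)\geq T^{k+\theta(s-k)}$, then $W(q)\gg T^{\theta-\eps/(s-k)}$. This happens for $\ll T^{1-\theta+\eps+\eps/(s-k)}$ values of $q\leq T$. All the upper bounds are proved.

For the lower bounds, Lemma \ref{flats} gives a $k$-dimensional subtorus $F$ and a point $x_0$ of finite order $q_0$ with $x_0+F\subset\overline K$. If $q_0\mid q$, then $K$ contains $q^k$ points of $q^{-1}\Z^d$ that are distinct modulo $\Z^d$. Since $b^jK=D_j+K$, it follows that
\begin{equation}\label{lower}
N_K(b^jq)\geq b^{sj}q^k\qquad(j\geq0,\ q_0\mid q).
\end{equation}
Taking $q=q_0$ gives $R_K(T)\gg T^s$. Taking $j=0$ gives $\sum_{q\leq T}N_K(q)\gg T^{k+1}$.

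If $k\geq1$, then $F$ has at least $\varphi(q)q^{k-1}$ points of exact order $q$, where $\varphi$ is Euler's function. Translating by $x_0$ and summing over $q\leq T/q_0$ gives $R_K(T)\gg T^{k+1}$. If $k=0$ and $s\geq1$, then $\max\{s,k+1\}=s$. This proves Theorem \ref{A}.

Finally, let $j$ be least with $b^{(s-k)j}\geq2^kT^{\theta(s-k)}$, so that $b^j\asymp T^\theta$. There are $\gg T^{1-\theta}$ multiples $q$ of $q_0$ with $T/2\leq b^jq\leq T$. By \eqref{lower}, each of them satisfies
\[
N_K(b^jq)\geq2^{-k}T^kb^{(s-k)j}\geq T^{k+\theta(s-k)}.
\]
This proves Theorem \ref{B}.\qed

\section{The Sierpi\'nski gasket}\label{gasket}
In this section $s=\log3/\log2$. We use the inequality $s>3/2$ twice.

Put $x_3=1-x_1-x_2$. In the coordinates $(x_1,x_2,x_3)$, the gasket consists of the sums $\sum_{j\geq1}2^{-j}v_j$, where each $v_j$ is a standard basis vector of $\R^3$. Permuting the coordinates preserves both $\G$ and the height.

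A point lies on an edge exactly when it has such a representation in which some basis vector occurs only finitely often. Equivalently, one of its coordinates is a dyadic rational. Let $\G^\circ$ be the set of points on no edge. At a point of $\G^\circ$ the coordinates have unique binary expansions, and at each place exactly one of them has the digit $1$.

\subsection{Points on the edges}
There are three outer edges, which we assign to generation $0$. For $j\geq1$, the triangles removed at the $j$th step have $3^j$ edges in total, which form generation $j$. The relative interiors of the edges are pairwise disjoint.

On an edge of generation $j$, one coordinate is a constant of height exactly $2^j$. Another coordinate $x$ runs through a dyadic interval of length $2^{-j}$. A rational point on this edge has height $\operatorname{lcm}(2^j,H(x))=2^jH(2^jx)$. So for $2^j\leq T$, the number of points of height at most $T$ on the edge is
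\[
1+\sum_{q\leq T/2^j}\varphi(q)=\frac3{\pi^2}\frac{T^2}{4^j}+O\Big(\frac{T\log T}{2^j}\Big),
\]
and for $2^j>T$ there are none. Repeated counting of endpoints contributes $O(T^s)$. Summing over the generations, we find that the edges contain
\begin{equation}\label{edges}
\frac{3T^2}{\pi^2}\Big(3+\sum_{j\geq1}\frac{3^j}{4^j}\Big)+O(T^s\log T)=\frac{18}{\pi^2}T^2+O(T^s\log T)
\end{equation}
points of height at most $T$.

The $3^j$ vertices of the triangles removed at step $j$ have height $2^j$. Thus $R_\G$ jumps by at least $T^s$ at $T=2^j$, and the error in Theorem \ref{C} is not $o(T^s)$.

The point $(1/7,2/7,4/7)$ lies in $\G^\circ$. Its $3^j$ images under the similarities of ratio $2^{-j}$ also lie in $\G^\circ$, and have height at most $7\cdot2^j$. So $\G^\circ$ contains $\gg T^s$ points of height at most $T$.

In view of \eqref{edges}, it remains to prove the matching upper bound for $\G^\circ$. Write $N^\circ(q)=\#(\G^\circ\cap q^{-1}\Z^2)$. Doubling modulo one maps $\G^\circ$ to itself and is at most three to one, so $N^\circ(2^aq)\leq3^aN^\circ(q)$. By summing over $a$, we see that it is enough to show that for every small $\eps>0$,
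\begin{equation}\label{odd}
\sum_{q\leq T,\ q\text{ odd}}N^\circ(q)\ll T^{s+O(\eps)}.
\end{equation}

\subsection{Biased coordinates}
Put $n=\lfloor\log_2T\rfloor+1$. Choose $\beta\in(0,1/10)$, depending only on $\eps$, so small that at most $2^{\eps n}$ binary words of length $2n$ contain $8\beta n$ or fewer ones.

We use the Erd\H os--Tur\'an inequality \cite[Chapter 2]{KN} in the following form. There are $A_0\in\mathbb N$ and $c\in(0,1)$, depending only on $\beta$, with this property: if the proportion of terms of a sequence $t_1,\dots,t_N\in\T$ lying in $[1/2,1)$ differs from $1/2$ by at least $\beta$, then
\begin{equation}\label{ET}
\Big|\frac1N\sum_{j=1}^Ne(ut_j)\Big|\geq2c\quad\text{for some integer }1\leq u\leq A_0.
\end{equation}

Put $\ell_1=(1,0)$, $\ell_2=(0,1)$ and $\ell_3=(-1,-1)$, so that $x_i\equiv\ell_i\cdot(x_1,x_2)\bmod1$. Let $\cH=\{u\ell_i:1\leq u\leq A_0,\ 1\leq i\leq3\}$ and $A=2A_0$. Choose a power $B$ of $2$ with $B^\eps\geq2^{\#\cH}(2A)^2$. Apply Proposition \ref{core} with these data, taking $M$ large enough that $L\geq2n$.

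Call a coordinate \emph{biased} if the proportion of ones among its first $L$ binary digits differs from $1/2$ by at least $\beta$. We divide the points in \eqref{odd} according to the number of biased coordinates.

\subsection{At least two biased coordinates}
By \eqref{ET}, for such a point $x$ there are linearly independent $h_1,h_2\in\cH$ with
\[
\Big|\frac1L\sum_{j=0}^{L-1}e(2^jh_a\cdot x)\Big|\geq2c\qquad(a=1,2).
\]
Fix $q$. Divide these points into $O(1)$ classes according to $h_1,h_2$ and the quadrants of $\mathbb C$ that contain the two averages. Every probability measure on one class then satisfies \eqref{bias} with $l=1$, both for $h_1$ and for $h_2$.

Pass to an $\cH$-homogeneous subset of a class by Lemma \ref{prune}. Let $m_2$ be the number of levels that lie in both $S(h_1)$ and $S(h_2)$, and let $m_1$ be the number that lie in exactly one. One of these two sets has at least $m_2+m_1/2$ elements, so Proposition \ref{core} gives
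\[
B^{m_2+m_1/2}\leq T^{5\eps}W(q).
\]
Every node has at most $3^{\log_2B}=B^s$ children. Together with \eqref{children}, this shows that the class has at most $B^{\eps m+sm_2+m_1}$ points. Since $s-1>1/2$ and $m_1+m_2\leq m$,
\[
sm_2+m_1\leq(m_2+m_1/2)+(s-1)m.
\]
So the class has at most $T^{s-1+O(\eps)}W(q)$ points. Summing over the classes and over $q$ gives a contribution $\ll T^{s+O(\eps)}$ to \eqref{odd}.

\subsection{At most one biased coordinate}
The three proportions of ones sum to $1$, and two of them are within $\beta$ of $1/2$. By symmetry we may assume that $x_3$ has at most $2\beta L$ ones among its first $L$ digits.

We first show that $x_3$ takes few values. Among the first $L$ places there are at least $L/(4n)$ disjoint blocks of length $2n$. In one of them, say at the places $j+1,\dots,j+2n$, the number $x_3$ has at most $8\beta n$ ones. Distinct rationals of height at most $T$ differ by more than $2^{-2n}$, so this block determines $2^jx_3\bmod1$. As the denominator is odd, $j$ and the block determine $x_3$. Thus $x_3$ takes at most $L2^{\eps n}\ll T^{2\eps}$ values, for all odd $q\leq T$ together.

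Fix one of these values. The fractional part of $2^jx_3$ is always at least $1/T>2^{-n}$, so any $n$ consecutive digits of $x_3$ include a one. Choose $\rho\in(0,1)$ so small that $r=\lceil\rho n\rceil$ satisfies $c^{-2r}\ll T^\eps$. Then choose an integer $M'\geq32e\,2^{1/\rho}$. There is a set $J$ of $M'n$ integers in $[0,M'n^2)$ such that $x_3$ has the digit $1$ at place $j+1$ for all $j\in J$.

At these places $x_1$ has the digit $0$. By \eqref{ET}, the polynomial $\Phi(t)=|J|^{-1}\sum_{j\in J}e(2^jt)$ satisfies $|\Phi(ux_1)|\geq c$ for some $1\leq u\leq A_0$. Let
\[
Z=2^{j_1}+\dots+2^{j_r}-2^{j_{r+1}}-\dots-2^{j_{2r}},
\]
with exponents independent and uniform on $J$. By orthogonality, the number of possible pairs $(q,x_1)$ is at most
\[
c^{-2r}\sum_{u\leq A_0}\sum_{q\leq T}\sum_{a=0}^{q-1}|\Phi(ua/q)|^{2r}=c^{-2r}\sum_{u\leq A_0}\sum_{q\leq T}q\,\PP(uZ\equiv0\bmod q).
\]
Lemma \ref{lac} gives $\PP(Z=0)\leq(32e/M')^r\leq1/T$. When $Z\neq0$ we have $\log|uZ|\ll(\log T)^2$, so Lemma \ref{rankin} applies. The last display is therefore $\ll T^{3/2+2\eps}$.

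A point is determined by $x_1$ and $x_3$. Summing over the values of $x_3$ gives a contribution $\ll T^{3/2+4\eps}$ to \eqref{odd}. Since $3/2<s$, this proves \eqref{odd} and completes the proof of Theorem \ref{C}.\qed

\section{Intrinsic Diophantine approximation}\label{dio}
We use the following case of the mass transference principle \cite[Theorem 3]{BV}. Let $K$ be a compact Ahlfors $s$-regular set. Let $B(x_i,r_i)$ be balls in $K$, with $r_i\to0$, such that every point of $K$ lies in infinitely many of them. Then for $w>1$, the set $\limsup_iB(x_i,r_i^w)$ has Hausdorff dimension at least $s/w$. Missing digits sets satisfy the open set condition, so they are Ahlfors $s$-regular.

\begin{proof}[Proof of Theorem \ref{D}]
By Theorem \ref{A}, the series $\sum_{r\in K\cap\mathbb Q^d}H(r)^{-vt}$ converges for $t>s/v$. After any finite number of them is discarded, the balls $B(r,H(r)^{-v})$ still cover the set in the theorem. This gives the upper bound.

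For the lower bound, fix a rational point $x_0\in K$, of height $q_0$. For $z\in D_j$, the point $r=b^{-j}(z+x_0)$ lies in $K$ and has height at most $q_0b^j$. For each $j$, the closed balls of radius $\sqrt d\,b^{-j}$ about these points cover $K$.

Let $w>v$. The corresponding balls of radius $(\sqrt d\,b^{-j})^w$ have a limsup set of dimension at least $s/w$. For large $j$, this radius is smaller than $H(r)^{-v}$. Hence every point of the limsup set outside the countable set $\mathbb Q^d$ has infinitely many distinct approximations of the required quality. Letting $w$ decrease to $v$ finishes the proof.
\end{proof}

\end{document}
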